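\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\<{\langle}
\def\>{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\MI}{MI}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Log-Sobolev inequalities in negative curvature]{Linear functions control the logarithmic Sobolev constant under negative and variable curvature bounds}
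\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a probability measure $e^{-V}dx$ on $\R^n$ with $\sigma$-subgaussian linear marginals satisfies a logarithmic Sobolev inequality with constant $C\sigma^2$, independently of $n$, as soon as $\Hess V\ge -c/\sigma^2$. The curvature bound is only needed on average along long segments. This is a dimension-free form of Wang's criterion. It extends beyond log-concavity the recently announced solution of Bizeul's conjecture, of which we also obtain a short proof. We derive dimension-free rates of convergence in Wasserstein distance, and show that the best constant $c$ is strictly smaller than Wang's threshold in fixed dimension.
\end{abstract}

\maketitle

\section{Introduction.}

Consider a probability measure $\mu(dx)=e^{-V(x)}dx$ on $\R^n$, and write $\mu(f)=\int f\,d\mu$. We are interested in bounds on the following two constants that do not depend on $n$.

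\begin{definition}
The Poincar\'e constant $C_P(\mu)$ and the logarithmic Sobolev constant $C_{LS}(\mu)$ are the smallest numbers such that, for all smooth bounded Lipschitz $f$,
\begin{gather*}
\Var_\mu(f)\le C_P(\mu)\,\mu(|\nabla f|^2),\\
\Ent_\mu(f^2):=\mu(f^2\log f^2)-\mu(f^2)\log\mu(f^2)\le C_{LS}(\mu)\,\mu(|\nabla f|^2).
\end{gather*}
\end{definition}

One always has $2C_P\le C_{LS}$. If $\Hess V\ge\rho\,\Id$ for a constant $\rho>0$, the Bakry--Emery criterion gives $C_{LS}(\mu)\le2/\rho$. We refer to \cite{BGL} for this result, and for the Herbst argument and the Holley--Stroock lemma used below.

When the curvature is not positive, some global information on $\mu$ has to be added. The simplest one concerns linear functions.

\begin{definition}
We say that $\mu$ is \emph{$(\sigma,M)$-subgaussian} if
\begin{equation}\label{eqsg}
\mu\big(e^{\<\theta,x\>}\big)\le M\,e^{\sigma^2|\theta|^2/2}\qquad\text{for all }\theta\in\R^n,
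\end{equation}
and \emph{$\sigma$-subgaussian} if this holds with $M=1$. For $\kappa\ge0$, we say that $\mu$ is \emph{$\kappa$-semi-log-concave} if $V+\kappa|x|^2/2$ is convex, with values in $(-\infty,+\infty]$.
\end{definition}

Such an assumption is necessary: by the Herbst argument, a centered $\mu$ is $\sigma$-subgaussian with $\sigma^2=C_{LS}(\mu)/2$. Conversely, Wang's criterion \cite{W97,W01} implies that a $\kappa$-semi-log-concave measure satisfying \eqref{eqsg} has a finite logarithmic Sobolev constant when $\kappa\sigma^2<1$. The resulting bound involves exponential moments of $|x|^2$, and so depends on the dimension. E.~Milman \cite{Mil} removed this dependence (see also \cite{GRS}) by assuming Gaussian concentration for \emph{all Lipschitz functions}, which is in general as hard to check as the conclusion.

A second way to go past the Bakry--Emery criterion is to use a variable bound
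\begin{equation}\label{eqvar}
\Hess V(x)\ge\rho(x)\,\Id,
\end{equation}
with $V$ of class $C^2$ and $\rho$ continuous. For positive $\rho$, Veysseire \cite{Vey} bounds the spectral gap from below by the harmonic mean of $\rho$. Cattiaux, Fathi and Guillin \cite{CFG}, whose paper was our starting point, allow $\rho$ to change sign and obtain Poincar\'e inequalities and Wasserstein rates. Their estimates take a transport-information inequality as an input, which they get from a Poincar\'e or logarithmic Sobolev inequality known beforehand. Their coupling argument brings out the average of $\rho$ along segments, and it is on this quantity that we place our assumption: for some $\kappa,\ell\ge0$,
\begin{equation}\label{eqseg}
\int_0^1\rho\big((1-s)x+sy\big)\,ds\ \ge\ -\kappa-\frac{\ell}{|x-y|}\qquad\text{for all }x\ne y.
\end{equation}
This holds when the integral of $(\rho+\kappa)_-$ on every line is at most $\ell$. It does not require $\rho$ to be bounded from below.

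\medskip

For \emph{log-concave} measures, linear functions have long been expected to determine both constants. For $C_P$ this is the conjecture of Kannan, Lov\'asz and Simonovits, recently proved in \cite{SZ,BKL,BK}. For $C_{LS}$, Bobkov \cite{Bob} obtained $C_{LS}\le Cn\sigma^2$. Bizeul \cite{Biz} replaced $n$ by $n^{1/2}$ and conjectured a dimension-free bound, Li and Zadik \cite{LZ} reached $n^{1/4}$, and a proof of the conjecture is given in the preprint \cite{OAI}. To our knowledge, no dimension-free statement of this kind was available in negative curvature. Our main result provides one.

\begin{theorem}\label{thmmain}
There is a universal constant $c>0$ with the following property. Let $\mu$ be a $(\sigma,M)$-subgaussian probability measure on $\R^n$, and let $0\le\kappa\le c/\sigma^2$.
\begin{enumerate}
\item If $\mu$ is $\kappa$-semi-log-concave, then $C_{LS}(\mu)\le C(M)\,\sigma^2$.
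\item If \eqref{eqvar} and \eqref{eqseg} hold, then $C_{LS}(\mu)\le C(M,\ell\sigma)\,\sigma^2$.
\end{enumerate}
The constants $C(\cdot)$ depend only on their arguments, and in particular not on $n$.
\end{theorem}

Thus, if $\mu$ is centered, $\sigma$ is its best subgaussian constant and $\Hess V\ge-c/\sigma^2$, then $2\sigma^2\le C_{LS}(\mu)\le C\sigma^2$. No smallness is asked of $M$ or $\ell\sigma$. On the other hand, $c$ cannot be taken close to Wang's value $1$. We shall exhibit measures with $\kappa\sigma^2=0.86$ and $M=1$ whose Poincar\'e constant grows at least linearly in $n$.

The case $\kappa>0$ is not a bounded or Lipschitz perturbation of the case $\kappa=0$. Already for a Gaussian measure, multiplying by $e^{\kappa|x|^2/2}$ produces a relative entropy of order $n$. Moreover, when Bochner's formula is applied to an extremal function, negative curvature creates errors of relative size $\kappa\,C_{LS}$, which is precisely the unknown. Our proof therefore has two parts. The first one shows that, after Gaussian smoothing, the logarithmic Sobolev constant cannot lie in a certain window between $\sigma^2$ and $1/\kappa$. The second one joins $\mu$ to a uniformly log-concave measure by a path along which both assumptions are preserved. The constant cannot jump over the window along this path.

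The first part shares its general scheme with \cite{OAI}, to which the following ideas should be credited: smoothing the measure, passing to an extremal law (as in Rothaus \cite{Rot}) whose score is almost a first eigenfunction, and integrating over all scales the information carried by Gaussian observations with a variable covariance. The proof in \cite{OAI} goes through a hierarchy of tensors of growing order and a limit law for matrix fluctuations. We stop at the Hessian, and get the contradiction from a factor $2$ due to its symmetry. We use neither the result of \cite{OAI} nor the KLS theorem. The second part relies on Csisz\'ar's entropic projection \cite{Csi}. The point is that its Lagrange multipliers add a \emph{convex} function to the potential.

\medskip

The paper is organized as follows. Section \ref{secprel} collects estimates on Gaussian smoothing and mutual information. Section \ref{secgap} establishes the forbidden window, and Section \ref{secproof} deduces Theorem \ref{thmmain}. Section \ref{secappl} contains applications to Wasserstein convergence and to non-convex gradient models. The counterexample is in Section \ref{secwang}.

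\section{Gaussian smoothing and information.}\label{secprel}

We may assume $n\ge2$, since $\mu$ can be multiplied by a one-dimensional Gaussian factor of variance $\sigma^2$. The standard Gaussian measure is $\gamma$, and $G,G'$ are standard Gaussian vectors, independent of each other and of the variable $Y$ below. We write $|\cdot|$ for Euclidean and Hilbert--Schmidt norms, $|\cdot|_{op}$ for the operator norm, and $\|Z\|^2=\E|Z|^2$. The relative entropy is $H(\nu|\mu)$, the Fisher information is $I(\nu|\mu)=\nu(|\nabla\log\frac{d\nu}{d\mu}|^2)$, and the mutual information is $\MI(X;U)$. Finally we set
\[
\lambda(\mu)=2/C_{LS}(\mu).
\]
This is the best constant in $2\lambda H(\cdot|\mu)\le I(\cdot|\mu)$, and it is at most the spectral gap.

\subsection{Three information inequalities.}

If $\zeta$ is $s$-subgaussian, the variational formula for the entropy gives $|\nu(x)|^2\le2s^2H(\nu|\zeta)$ for every $\nu$. Hence, for any random vector $X$ and any random variable $U$,
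\begin{equation}\label{eqpred}
\|\E[X|U]\|^2\le2s^2\,\E H\big(\Law(X|U)\,\big|\,\zeta\big)=2s^2\big(H(\Law(X)|\zeta)+\MI(X;U)\big).
\end{equation}

Next, let $U=\sqrt t\,Z+G'$, with $Z$ square integrable and independent of $G'$. By \cite{GSV}, the derivative of $\MI(Z;U)$ in $t$ is $\frac12\|Z-\E[Z|U]\|^2$, which is non-increasing in $t$. Therefore
\begin{equation}\label{eqmmse}
\frac t2\big(\|Z\|^2-\|\E[Z|U]\|^2\big)\le\MI(Z;U)\le\frac t2\|Z\|^2 .
\end{equation}

A logarithmic Sobolev inequality gives another upper bound. Our convention is $(\nabla b)_{ij}=\partial_jb_i$.

\begin{lemma}\label{lemchannel}
Let $Y$ have a law $\nu$ with smooth positive density and $\lambda(\nu)\ge\lambda>0$. Let $b$ be a vector field and $Q$ a matrix field, both locally Lipschitz and in $L^2(\nu)$. Put $Z=b(Y)+Q(Y)G$, $U=\sqrt t\,Z+G'$ and $\Sigma=\Id+tQQ^\top$. Then, all fields being evaluated at $Y$,
\[
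\MI(Z;U)\le\frac12\,\E\log\det\Sigma+\frac t{2\lambda}\|\Sigma^{-1/2}\nabla b\|^2+\frac1{4\lambda}\sum_j\|\Sigma^{-1/2}(\partial_j\Sigma)\Sigma^{-1/2}\|^2 .
\]
\end{lemma}

\begin{proof}
The chain rule gives $\MI(Z;U)=\MI((Y,G);U)=\MI(Y;U)+\frac12\E\log\det\Sigma$. Given $Y=y$, the vector $U$ has the Gaussian density $p(u|y)$ with mean $\sqrt t\,b(y)$ and covariance $\Sigma(y)$. Apply the logarithmic Sobolev inequality to the bounded locally Lipschitz function $\sqrt{p(u|\cdot)}$:
\[
\MI(Y;U)=\int\Ent_\nu\big(p(u|\cdot)\big)\,du\le\frac1{2\lambda}\sum_j\E\int\frac{(\partial_{y_j}p(u|Y))^2}{p(u|Y)}\,du .
\]
The last integral is the Fisher information of a Gaussian family. It is equal to $t|\Sigma^{-1/2}\partial_jb|^2+\frac12|\Sigma^{-1/2}(\partial_j\Sigma)\Sigma^{-1/2}|^2$.
\end{proof}

\subsection{The smoothed measure.}

Let $m=\mu*\gamma=e^{-\widetilde V}dy$. For $y\in\R^n$, let $\pi_y$ be the probability measure proportional to $e^{\<x,y\>-|x|^2/2}\mu(dx)$, with barycenter $a(y)$ and covariance matrix $K(y)$. Then
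\[
\mu=\int\pi_y\,m(dy),\qquad\nabla a=K,\qquad A:=\Hess\widetilde V=\Id-K .
\]
The next estimates are standard. The third one is the two-scale argument used for instance in \cite{BB}.

\begin{lemma}\label{lemsmooth}
Assume that $\mu$ is $\kappa$-semi-log-concave with $\kappa\le1/2$. Then
\begin{enumerate}
\item $0\le K\le(1+2\kappa)\Id$, so that $-2\kappa\,\Id\le A\le\Id$;
\item $|K(y+h)-K(y)|\le6|h|$ and $H(\pi_{y+h}|\pi_y)\le|h|^2$;
\item $C_{LS}(\mu)\le4+4\,C_{LS}(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The measure $\pi_y$ is $(1-\kappa)$-uniformly log-concave. So $C_P(\pi_y)\le1+2\kappa\le2$ and $C_{LS}(\pi_y)\le4$, which gives (1).

For a symmetric matrix $B$, the number $\<\partial_hK(y),B\>$ is the covariance under $\pi_y$ of $\<h,x\>$ and $\<B(x-a(y)),x-a(y)\>$. By the Poincar\'e inequality their variances are at most $2|h|^2$ and $16|B|^2$. Hence $|\partial_hK|\le6|h|$. Also $H(\pi_{y+h}|\pi_y)=\int_0^1s\<K(y+sh)h,h\>ds\le|h|^2$.

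For (3), put $F(y)=\pi_y(f^2)$, so that $\nabla F(y)=\pi_y(f^2\,(x-a(y)))$. Since $K\le2\,\Id$ everywhere, the centered translate of $\pi_y$ is $\sqrt2$-subgaussian. It follows that $|\nabla\sqrt F|^2\le\Ent_{\pi_y}(f^2)\le4\pi_y(|\nabla f|^2)$. We conclude with the identity $\Ent_\mu(f^2)=\int\Ent_{\pi_y}(f^2)\,m(dy)+\Ent_m(F)$.
\end{proof}

We shall use E.~Milman's theorem in the following form.

\begin{theorem}[\cite{Mil}]\label{thmmil}
Let $\alpha>0$, and let $m=e^{-\widetilde V}dy$ with $\widetilde V$ smooth and $\Hess\widetilde V\ge-\frac\alpha4\Id$. Assume that for each $1$-Lipschitz $f$ there is a number $c_f$ such that $m(|f-c_f|>r)\le Me^{-\alpha r^2}$ for all $r>0$. Then $C_{LS}(m)\le B(M)/\alpha$, where $B(M)>1$ depends only on $M$.
\end{theorem}

Indeed, scale so that $\alpha=1$. If $m(E)\ge1/2$ and $f=\dist(\cdot,E)$, then $c_f^2\le\log(2M)$, so that $m(f\ge r)\le2M^2e^{-r^2/2}$. By \cite[Theorem 1.2]{Mil}, the isoperimetric profile of $m$ is at least $c(M)\,v\sqrt{\log(1/v)}$ for $v\le1/2$. This Gaussian isoperimetric inequality implies the logarithmic Sobolev inequality, see \cite{Bob}.

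\section{A forbidden window for the logarithmic Sobolev constant.}\label{secgap}

This section is devoted to the following self-improvement property.

\begin{proposition}\label{propgap}
For every $B>1$ there is $\lambda_B>0$ such that the following holds for all $0<\lambda\le\lambda_B$, in every dimension. Let $\mu$ be $\lambda^2$-semi-log-concave and $\lambda^2$-subgaussian, and let $m=\mu*\gamma$. If $\lambda(m)\ge\lambda/B$, then $\lambda(m)\ge\lambda$.
\end{proposition}

We assume that $\lambda/B\le\lambda(m)<\lambda$ and look for a contradiction. In this section, $o(\cdot)$ and $O(\cdot)$ refer to $\lambda\to0$ with $B$ fixed, and are \emph{uniform in $n$ and $\mu$}. We set
\[
\varepsilon=2\lambda^2,\qquad\tau=\lambda^{-4/5},\qquad t=\lambda^{-7/5},\qquad\delta=\lambda^{11/10},
\]
so that
\begin{equation}\label{eqparam}
\lambda\tau=o(1),\qquad\lambda^{-1}+t=o(\tau^2),\qquad\delta=o(\lambda),\qquad t\tau\delta^2=1 .
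\end{equation}
The measure $m$ is $\sqrt2$-subgaussian. By Lemma \ref{lemsmooth}, the matrix $A_\varepsilon:=A+\varepsilon\,\Id$ satisfies $0\le A_\varepsilon\le2\,\Id$.

\subsection{An extremal measure.}

\begin{lemma}\label{lemextr}
Among probability measures of finite Fisher information, the functional $J(\nu)=I(\nu|m)-2\lambda H(\nu|m)$ has a minimizer $\nu=e^\varphi m$, with $\varphi$ smooth and not constant. Moreover $\lambda(\nu)\ge\lambda$. If $w=\nabla\varphi$ and $\cL=\Delta+\<w-\nabla\widetilde V,\nabla\>$ is the generator associated with $\nu$, then
\begin{equation}\label{eqw}
\cL w=(A-\lambda\,\Id)\,w .
\end{equation}
\end{lemma}

\begin{proof}
Here $D$ denotes finite constants that may depend on $n$. Since $m(e^{|y|^2/8})<\infty$, we have $W_2^2(\cdot,m)\le16H(\cdot|m)+D$. The HWI inequality \cite{OV} reads $H\le W_2\sqrt I+\frac\varepsilon2W_2^2$, and so $H\le16I+W_2^2/32$ for small $\lambda$. Hence $H\le32I+D$, that is,
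\begin{equation}\label{eqdef}
\Ent_m(g^2)\le128\,m(|\nabla g|^2)+D\,m(g^2).
\end{equation}

Let $f_j^2m$, with $f_j\ge0$, be a minimizing sequence. By \eqref{eqdef}, $(f_j)$ is bounded in $H^1(m)$ and $(f_j^2)$ is uniformly integrable. Using Rellich's theorem we may assume that $f_j\to f$ weakly in $H^1(m)$, strongly in $L^2(m)$ and almost everywhere. Put $g_j=f_j-f$. The integral of $f_j^2\log f_j^2$ on the set $\{f_j\le2+2f\}$ tends to $m(f^2\log f^2)$ by dominated convergence. Outside this set, $2\le f_j\le2g_j$. Applying \eqref{eqdef} to $2g_j$, we see that the remaining integral is at most $512\,m(|\nabla g_j|^2)$, up to a term tending to $0$. Since $m(|\nabla f_j|^2)-m(|\nabla g_j|^2)\to m(|\nabla f|^2)$, the measure $\nu=f^2m$ is a minimizer as soon as $1024\lambda\le4$. The minimum $J_*$ is negative because $\lambda(m)<\lambda$, so $f$ is not constant.

With $L=\Delta-\<\nabla\widetilde V,\nabla\>$, the Euler equation is
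\[
-4Lf=2\lambda f\log f^2+J_*f .
\]
Elliptic regularity, and the strong maximum principle of \cite{Vaz} applied to $fe^{-\widetilde V/2}$, show that $f$ is positive and smooth. Writing $f=e^{\varphi/2}$ we get $2L\varphi+|\nabla\varphi|^2+2\lambda\varphi=-J_*$, and the gradient of this identity is \eqref{eqw}. Finally, for $g\in C_c^\infty$ with $\nu(g^2)=1$, an integration by parts and the Euler equation give
\[
0\le J(g^2\nu)-J_*=4\nu(|\nabla g|^2)-2\lambda\Ent_\nu(g^2).\qedhere
\]
\end{proof}

From now on $Y$ has law $\nu$, and fields are evaluated at $Y$ unless otherwise indicated. We put
\[
\cI=\|w\|^2>0,\qquad\cE=\lambda\cI,\qquad k=H(\nu|m).
\]
The assumption $\lambda(m)\ge\lambda/B$ gives $k\le B\cI/(2\lambda)$. We first show that $w(Y)$ is hard to predict.

\begin{lemma}\label{lemscore}
If a random variable $U$ satisfies $\MI(Y;U)\le t\,\cI$, then $\|\E[w|U]\|^2=o(\cI)$, uniformly in $U$. In particular $|\E w|^2=o(\cI)$.
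\end{lemma}

\begin{proof}
Let $\nu'$ minimize $H(\cdot|m)+W_2^2(\cdot,\nu)/(2\tau)$. Let $(Y,Y')$ be an optimal coupling of $\nu$ and $\nu'$, with $Y'$ independent of $U$ given $Y$, and set $\xi=(Y-Y')/\tau$. We use two standard facts, for which see \cite[Sections 10.1 and 10.4]{AGS}. First, $\xi=\nabla\log\frac{d\nu'}{dm}(Y')$, so that $I(\nu'|m)=\|\xi\|^2$. Second, $H(\cdot|m)$ is $(-\varepsilon)$-displacement convex. Its tangent inequalities at $\nu'$ and at $\nu$ show that $d=k-H(\nu'|m)\ge0$ satisfies
\[
\tau\|\xi\|^2-\tfrac12\varepsilon\tau^2\|\xi\|^2\ \le\ d\ \le\ \tau\,\E\<w,\xi\>+\tfrac12\varepsilon\tau^2\|\xi\|^2 .
\]
Thus $\E\<w,\xi\>\ge(1-\varepsilon\tau)\|\xi\|^2$, which gives $\|\xi\|^2=O(\cI)$ and $d=O(\tau\cI)$. Since $J(\nu')\ge J(\nu)$, we also have $\|\xi\|^2\ge\cI-2\lambda d=(1-o(1))\cI$. Therefore
\[
\|w-\xi\|^2\le\cI-(1-2\varepsilon\tau)\|\xi\|^2=o(\cI).
\]
Now apply \eqref{eqpred} with $\zeta=m$ to $Y$ and to $Y'$. As $\MI(Y';U)\le\MI(Y;U)$, we obtain $\|\E[\xi|U]\|^2\le16(k+t\cI)/\tau^2$, which is $o(\cI)$ by \eqref{eqparam}.
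\end{proof}

\subsection{A slowly varying field of symmetric matrices.}

We now replace $\Hess\varphi$ by a truncation whose gradient can be controlled.

\begin{lemma}\label{lemN}
There is a locally Lipschitz field $N$ of symmetric matrices such that $|N|_{op}\le\delta$ everywhere and
\[
\|N\|^2=(1+o(1))\,\cE,\qquad\|\nabla N\|^2\le(1+o(1))\,\lambda\cE,\qquad\E\Tr(N^2A_\varepsilon)=o(\cE).
\]
\end{lemma}

\begin{proof}
Let $S=\nabla w=\Hess\varphi$. Let $\chi_R=\chi(\cdot/R)$, where $\chi\in C_c^\infty$ takes values in $[0,1]$ and equals $1$ near the origin.

\smallskip
\emph{Step 1: $w$ is almost an eigenfunction.} We have
\[
\|\nabla(\chi_Rw)\|^2=-\E\big[\chi_R^2\<w,\cL w\>\big]+\E\big[|\nabla\chi_R|^2|w|^2\big].
\]
So \eqref{eqw} and Fatou's lemma give $\|S\|^2\le(\lambda+\varepsilon)\cI$. By Lemma \ref{lemscore}, $w_0=w-\E w$ satisfies $\|w_0\|^2=(1-o(1))\cI$. Its spectral measure $\mathsf e$ for $-\cL$, summed over the coordinates, is carried by $[\lambda,\infty)$. In particular $\|S\|^2=(1+o(1))\cE$. Define the smooth fields $z=\lambda(-\cL)^{-1}w_0$ and $T=\nabla z$. Then $\|T\|\le\|S\|$ and
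\begin{equation}\label{eqST}
\|S-T\|^2=\int\frac{(x-\lambda)^2}x\,\mathsf e(dx)\le\|S\|^2-\lambda\|w_0\|^2=o(\cE).
\end{equation}
Differentiating $-\cL z=\lambda w_0$, we find
\begin{equation}\label{eqT}
-\cL T+TA_\varepsilon=\lambda S+TS+\varepsilon T .
\end{equation}

\emph{Step 2: truncation.} Let $P$ be obtained from $T$ by replacing each singular value $s_i$ by $\min(s_i,\delta)$. This is the Euclidean projection of $T$ on the convex set $\mathcal B=\{|\cdot|_{op}\le\delta\}$. So $P$ is locally Lipschitz and $\<\partial_jT,\partial_jP\>\ge|\partial_jP|^2$ almost everywhere. Moreover $P^\top T$ is symmetric and $P^\top T\ge P^\top P$. Finally $\<\partial_jT,P\>=\partial_j\Psi$, where $\Psi=\frac12(|T|^2-\dist(T,\mathcal B)^2)$ satisfies $0\le\Psi\le\delta\sqrt n\,|T|$. Take the scalar product of \eqref{eqT} with $\chi_RP$ and integrate by parts. Since $|\<TS,P\>|\le\delta|T||S|$, we get
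\[
\E\Big[\chi_R\big(|\nabla P|^2+|PA_\varepsilon^{1/2}|^2\big)\Big]-\E[\Psi\,\cL\chi_R]\le(\lambda+\delta+\varepsilon)\|S\|^2 .
\]
The function $\Psi$ and the fields $w$ and $\nabla\widetilde V$ are in $L^2(\nu)$, so the second expectation tends to $0$ as $R\to\infty$. Hence
\begin{equation}\label{eqP}
\|\nabla P\|^2+\|PA_\varepsilon^{1/2}\|^2\le(1+o(1))\,\lambda\cE .
\end{equation}

\emph{Step 3: the truncation removes almost nothing.} Let $Z=w+\sqrt\tau\,PG$ and $U=\sqrt t\,Z+G'$. We have $\|Z-w\|^2=\tau\|P\|^2=o(\cI)$. By \eqref{eqmmse}, $\MI(Y;U)\le\MI(Z;U)\le t\cI$. Lemma \ref{lemscore} then gives $\|\E[Z|U]\|^2=o(\cI)$, and \eqref{eqmmse} yields
\[
\MI(Z;U)\ge(1-o(1))\,t\cI/2 .
\]
We compare this with Lemma \ref{lemchannel}, in which $\Sigma=\Id+t\tau PP^\top=\Id+\delta^{-2}PP^\top$. The first term there is at most $t\tau\|P\|^2/2=o(t\cI)$. Since $|\Sigma^{-1/2}P|_{op}\le(t\tau)^{-1/2}$, we have $|\Sigma^{-1/2}(\partial_j\Sigma)\Sigma^{-1/2}|\le2\sqrt{t\tau}\,|\partial_jP|$. So the third term is at most $t\tau\|\nabla P\|^2/\lambda=o(t\cI)$. It follows that $\|\Sigma^{-1/2}S\|^2\ge(1-o(1))\cE$, and by \eqref{eqST} the same holds with $T$ in place of $S$. But, pointwise,
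\[
|\Sigma^{-1/2}T|^2=\sum_i\frac{s_i^2}{1+\min(s_i/\delta,1)^2}\le|T|^2-\frac12|T-P|^2 .
\]
Hence $\|T-P\|^2=o(\cE)$, and so $\|S-P\|^2=o(\cE)$.

\smallskip
Now take $N=(P+P^\top)/2$. As $S$ is symmetric, $\|S-N\|\le\|S-P\|$, which gives the first estimate. The other two follow from \eqref{eqP}, because $\|\nabla N\|\le\|\nabla P\|$ and $\|NA_\varepsilon^{1/2}\|\le\|PA_\varepsilon^{1/2}\|+\sqrt2\,\|N-P\|$.
\end{proof}

\subsection{Proof of Proposition \ref{propgap}.}

We show that a field such as $N$ cannot exist. Fix $t_0=10^{10}$. For $s>0$ let $q_s(x)=x^4/(s^4+x^4)$ and
\[
Q_s=q_s(N)^{1/2}=N^2(s^4\Id+N^4)^{-1/2},\qquad Z_s=Q_sG,\qquad U_s=\sqrt{t_0}\,Z_s+G' .
\]
We shall estimate from both sides the quantity
\[
\mathcal M=\int_0^\lambda\MI(Z_s;U_s)\,s\,ds .
\]
Note that $\int_0^\infty q_s(x)\,s\,ds=\frac\pi4x^2$, and that the range $s>\lambda$ contributes at most $x^4/(2\lambda^2)$. Since $|N|_{op}\le\delta=o(\lambda)$, Lemma \ref{lemN} gives
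\begin{equation}\label{eqscales}
\int_0^\lambda\|Q_s\|^2s\,ds=\Big(\frac\pi4+o(1)\Big)\cE,\qquad\int_0^\lambda\E\Tr(Q_s^2A_\varepsilon)\,s\,ds=o(\cE).
\end{equation}

\emph{Lower bound.} The vector $Z_s$ lies in directions where $A$ is small, that is, where $\nabla a$ is close to the identity. It is therefore close to an increment of $a$, and inherits the subgaussian behavior of $\mu$. To make this precise, drop the index $s$ and put
\[
\xi=\lambda^{-1}\big(a(Y+\lambda Z)-a(Y)\big).
\]
We have $|\xi|\le(1+\varepsilon)|Z|$ and $\|Z\|=\|Q\|$. Integrate by parts in $G$, and use Lemma \ref{lemsmooth}(2) together with $|Q^2|\le|Q|$:
\[
\E\<\xi,Z\>=\E\Tr\big(Q^2K(Y+\lambda Z)\big)\ge(1-6\lambda)\|Q\|^2-\E\Tr(Q^2A_\varepsilon).
\]
Thus
\begin{equation}\label{eqxi}
\|\xi-Z\|^2\le O(\lambda)\|Q\|^2+2\,\E\Tr(Q^2A_\varepsilon).
\end{equation}
Let $h=0$ or $h=\lambda Z$, and let $X$ have law $\pi_{Y+h}$ given $(Y,G,G')$. We compare the law of $(Y,X)$ given $U$ with $m(dy)\pi_y(dx)$, whose second marginal is $\mu$. The chain rule, the convexity of the entropy and Lemma \ref{lemsmooth}(2) give
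\begin{align*}
\E H\big(\Law(X|U)\,\big|\,\mu\big)&\le\E H\big(\Law(Y|U)\,\big|\,m\big)+\E H(\pi_{Y+h}|\pi_Y)\\
&\le k+\MI(Y;U)+\lambda^2\|Q\|^2\ \le\ k+t_0\|Q\|^2 ,
\end{align*}
where the last step uses \eqref{eqmmse}. Now $\E[X|U]=\E[a(Y+h)|U]$ and $\mu$ is $\lambda^2$-subgaussian. So \eqref{eqpred} gives $\|\E[\xi|U]\|^2\le8\lambda^2(k+t_0\|Q\|^2)$. Together with \eqref{eqxi}, this shows that, uniformly in $s$,
\[
\|\E[Z_s|U_s]\|^2\le16\lambda^2k+O(\lambda)\|Q_s\|^2+4\,\E\Tr(Q_s^2A_\varepsilon).
\]
We insert this in \eqref{eqmmse} and integrate. Using \eqref{eqscales} and $\lambda^4k=o(\cE)$, we obtain
\begin{equation}\label{eqlower}
\mathcal M\ge(1-o(1))\,\frac{\pi t_0}8\,\cE .
\end{equation}

\emph{Upper bound.} We apply Lemma \ref{lemchannel} with $b=0$ and $\Sigma=\Id+t_0q_s(N)$. Since
\[
\int_0^\infty\log\big(1+t_0x^4/s^4\big)\,s\,ds=\frac\pi2\sqrt{t_0}\,x^2,
\]
the first term contributes at most $\frac\pi4\sqrt{t_0}\,\|N\|^2$ to $\mathcal M$. For the third term, fix a point where $N$ is differentiable, and an orthonormal eigenbasis of $N$ at this point, with eigenvalues $x_i$. In this basis $(\partial_j\Sigma)_{il}=t_0\,q_s[x_i,x_l]\,(\partial_jN)_{il}$. Here $q_s[x,x']$ is the divided difference of $q_s$, equal to $q_s'(x)$ if $x=x'$ (see \cite[Theorem V.3.3]{Bha}). So the third term contributes at most
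\[
\frac{t_0}{4\lambda}\,\E\sum_{i,j,l}\Theta(x_i,x_l)(\partial_jN)_{il}^2,\quad\text{where}\quad\Theta(x,x')=\int_0^\infty\frac{t_0\,q_s[x,x']^2\;s\,ds}{(1+t_0q_s(x))(1+t_0q_s(x'))}.
\]

We claim that $\Theta\le3\pi/8$. Since $\Theta$ is symmetric and $\Theta(0,0)=0$, we may assume $|x'|\le|x|$ and $x\ne0$. If $|x'|\le|x|/5$, we use $0\le t_0(q_s(x)-q_s(x'))\le1+t_0q_s(x)$ to get
\[
\Theta(x,x')\le\int_0^\infty\frac{q_s(x)-q_s(x')}{(x-x')^2}\,s\,ds=\frac\pi4\,\frac{x+x'}{x-x'}\le\frac{3\pi}8 .
\]
If $|x'|\ge|x|/5$, we use $|q_s[x,x']|\le4|x|^3/(s^4+x'^4)$ and $q_s(x)\ge q_s(x')$ to get
\[
\Theta(x,x')\le\int_0^\infty\frac{16\,t_0\,x^6}{(s^4+t_0x'^4)^2}\,s\,ds=\frac{2\pi}{\sqrt{t_0}}\Big(\frac x{x'}\Big)^6\le\frac{5\pi}{16}.
\]
This proves the claim. By Lemma \ref{lemN},
\[
\mathcal M\le\frac\pi4\sqrt{t_0}\,\|N\|^2+\frac{3\pi t_0}{32\lambda}\|\nabla N\|^2\le\Big(\frac2{\sqrt{t_0}}+\frac34+o(1)\Big)\frac{\pi t_0}8\,\cE .
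\]
As $\cE>0$, this contradicts \eqref{eqlower} for small $\lambda$. Proposition \ref{propgap} is proved. \qed

\begin{remark}
The gain in the last estimate comes from the symmetry of $N$. Rotating an eigenvector towards a much smaller eigenvalue affects two entries of $\partial_jN$, while the Gaussian observation sees a single rotation. This is why we work with the Hessian of $\varphi$, and why no higher derivative is needed. \hfill$\diamondsuit$
\end{remark}

\section{Proof of Theorem \ref{thmmain}.}\label{secproof}

\subsection{Entropic projections.}

Fix a finite $\frac12$-net $\mathcal N$ of the unit sphere and a number $r>0$. Consider the \emph{convex} functions
\[
u_e(x)=\exp\big(\<e,x\>^2/r^2\big)-2,\qquad e\in\mathcal N.
\]
Suppose that $\zeta(u_e)\le0$ for all $e\in\mathcal N$. The Orlicz $\psi_2$-norm of $\<\theta,x\>$ under $\zeta$ is a seminorm in $\theta$ which is at most $r$ on $\mathcal N$, hence at most $2r$ on the sphere. So the barycenter of $\zeta$ has norm at most $2r$, and its centered translate is $C_0r$-subgaussian for a universal $C_0$ (see \cite[Sections 2.5 and 2.6]{Ver}). Conversely, if $\eta$ is $s$-subgaussian, $|e|=1$ and $0\le2\alpha s^2<1$, averaging \eqref{eqsg} over a Gaussian $\theta$ gives
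\begin{equation}\label{eqpsi}
\eta\big(e^{\alpha\<e,x\>^2}\big)\le(1-2\alpha s^2)^{-1/2}.
\end{equation}

\begin{lemma}\label{lemproj}
Let $\omega$ be a probability measure. Assume that some $\eta$ satisfies $H(\eta|\omega)<\infty$ and $\eta(u_e)\le-1/2$ for all $e\in\mathcal N$. Then
\[
F(\beta)=\log\omega\big(e^{-\sum_e\beta_eu_e}\big)\ \ge\ \frac12\sum_e\beta_e-H(\eta|\omega)
\]
on $[0,\infty)^{\mathcal N}$, and $F$ attains its minimum there. The probability measure $\omega^\flat=e^{-\sum\beta_eu_e-F(\beta)}\omega$ is the same for all minimizers $\beta$, and:
\begin{enumerate}
\item $\omega^\flat(u_e)\le0$ for all $e$;
\item $H(\eta'|\omega^\flat)\le H(\eta'|\omega)$ whenever $\eta'(u_e)\le0$ for all $e$;
\item the density of $\omega^\flat$ with respect to $\omega$ is log-concave.
\end{enumerate}
\end{lemma}

\begin{proof}
The lower bound on $F$ is the variational formula for the entropy. Since $u_e\ge-1$, $F$ is continuous, so it has a minimizer. Two minimizers give the same measure, by the equality case in H\"older's inequality. By monotone convergence, the right derivative of $F$ in $\beta_e$ at a minimizer is $-\omega^\flat(u_e)$, which proves (1). For (2), write $H(\eta'|\omega^\flat)=H(\eta'|\omega)+\sum\beta_e\eta'(u_e)+F(\beta)$ and use $F(\beta)\le F(0)=0$. Property (3) holds because $\beta_e\ge0$.
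\end{proof}

\subsection{The case $M=1$.}\label{subsectight}

Let $B=B(3)$ be given by Theorem \ref{thmmil}, and fix $\lambda=\min(\lambda_B,1/16)$, which is a universal number. By homogeneity we may assume that $2C_0\sigma=\lambda^2$. If $c$ is small enough, then $\kappa\le\lambda^2$.

Take $r=2\sigma$, so that $\mu(u_e)\le\sqrt2-2\le-1/2$ by \eqref{eqpsi}. For $t\in[0,2]$, let $\omega_t$ be the probability measure proportional to $e^{-t|x|^2/2}\mu$. Lemma \ref{lemproj} applies to $\omega_t$ with $\eta=\mu$, and we set
\[
\mu_t=\omega_t^\flat,\qquad m_t=\mu_t*\gamma .
\]
Each $\mu_t$ is $\lambda^2$-semi-log-concave, and its centered translate is $\lambda^2$-subgaussian. Also $\mu_0=\mu$, by Lemma \ref{lemproj}(2) with $\eta'=\mu$. The corresponding function $F_t(\beta)$ is continuous in $(t,\beta)$ and coercive uniformly in $t$. So when $t_j\to t$, minimizers of $F_{t_j}$ stay bounded and accumulate only at minimizers of $F_t$. By dominated convergence and the uniqueness of $\omega_t^\flat$, the paths $t\mapsto\mu_t$ and $t\mapsto m_t$ are continuous in total variation.

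Let $\mathcal T=\{t\in[0,2]:\lambda(m_t)\ge\lambda\}$. This set is closed. It contains $2$, because $\mu_2$ is $1$-uniformly log-concave, which gives $\lambda(m_2)\ge1/2$. Let us show that it is open. If $t\in\mathcal T$ and $f$ is $1$-Lipschitz, the Herbst argument gives $m_t(|f-m_t(f)|>R)\le2e^{-\lambda R^2/2}$. We claim that for all $t'$ in a neighborhood of $t$ which does not depend on $f$,
\begin{equation}\label{eqopen}
m_{t'}\big(|f-m_t(f)|>R\big)\le3e^{-\lambda R^2/2}\qquad\text{for all }R>0.
\end{equation}
Indeed $|f(y)-m_t(f)|\le|y|+m_t(|\cdot|)$ and $\sup_{t'}m_{t'}(e^{|y|^2/16})<\infty$. As $\lambda/2<1/16$, \eqref{eqopen} holds for all $t'$ and $f$ once $R$ exceeds some $R_n$. For $R\le R_n$, it holds as soon as the total variation distance between $m_t$ and $m_{t'}$ is at most $e^{-\lambda R_n^2/2}$.

The curvature of $m_{t'}$ is at least $-2\lambda^2\ge-\lambda/8$. So Theorem \ref{thmmil}, with $\alpha=\lambda/2$, gives $\lambda(m_{t'})\ge\lambda/B$. Proposition \ref{propgap}, applied to the centered translate of $\mu_{t'}$, improves this to $\lambda(m_{t'})\ge\lambda$. Thus $\mathcal T$ is open, and so $\mathcal T=[0,2]$. By Lemma \ref{lemsmooth}(3), $C_{LS}(\mu)\le4+8/\lambda$, which is a universal multiple of $\sigma^2$. \qed

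\subsection{The case of a general $M$.}

We must check that $c$ does not depend on $M$. Let $E_0,E_1$ be Borel sets of positive measure, and put
\[
D=1+\log\frac M{\mu(E_0)\mu(E_1)}.
\]
We shall prove that, for a universal $C_1$,
\begin{equation}\label{eqdist}
\dist(E_0,E_1)^2\le C_1\sigma^2D .
\end{equation}

Let $\Lambda_i(\theta)=\log\mu(\mathbf 1_{E_i}e^{\<\theta,x\>})$. By \eqref{eqsg}, the function $\Lambda_i(\theta)-\sigma^2|\theta|^2$ has a maximizer $\theta_i$, and
\[
\log\mu(E_i)\le\Lambda_i(\theta_i)-\sigma^2|\theta_i|^2\le\log M-\sigma^2|\theta_i|^2/2 .
\]
Thus $\sigma^2|\theta_i|^2\le2D$. Put $\eta_i=\mathbf 1_{E_i}e^{\<\theta_i,x\>-\Lambda_i(\theta_i)}\mu$. By maximality, $\eta_i$ has barycenter $b_i=2\sigma^2\theta_i$, and its centered translate is $\sqrt2\sigma$-subgaussian. Moreover
\[
|b_i|^2\le8\sigma^2D,\qquad H(\eta_i|\mu)=2\sigma^2|\theta_i|^2-\Lambda_i(\theta_i)\le3D .
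\]

The barycenters may be large, so we compress the directions that they span. Write $x=x'+x''$, where $x'$ is the orthogonal projection of $x$ on the span of $b_0$ and $b_1$. Then $\eta_i(|x'|^2)\le12\sigma^2D$. Let $\Phi(x)=D^{-1/2}x'+x''$. Denote by $\widetilde\eta_i$ the image of $\eta_i$ under $\Phi$, and by $\omega$ the image of the probability measure proportional to $e^{-\kappa|x'|^2/2}\mu$. The density of $\omega$ is $e^{\kappa|x''|^2/2}$ times a log-concave function, so $\omega$ is $\kappa$-semi-log-concave. If $c\le1/6$, then
\[
H(\widetilde\eta_i|\omega)\le3D+6\kappa\sigma^2D\le4D .
\]
The barycenter of $\widetilde\eta_i$ has norm at most $\sqrt8\sigma$, and its centered translate is still $\sqrt2\sigma$-subgaussian. With $r=12\sigma$, \eqref{eqpsi} gives $\widetilde\eta_i(u_e)\le e^{1/9}(17/18)^{-1/2}-2\le-1/2$. So Lemma \ref{lemproj} applies to $\omega$.

After decreasing $c$ by a universal factor, Subsection \ref{subsectight} applies to the centered translate of $\omega^\flat$, and gives $C_{LS}(\omega^\flat)\le C\sigma^2$ with $C$ universal. Talagrand's transport inequality \cite{OV,BGL01} and Lemma \ref{lemproj}(2) then yield
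\[
W_2^2(\widetilde\eta_i,\omega^\flat)\le C\sigma^2H(\widetilde\eta_i|\omega^\flat)\le4C\sigma^2D .
\]
Since $|x-y|^2\le|\Phi(x)-\Phi(y)|^2+2|x'|^2+2|y'|^2$, we get $W_2^2(\eta_0,\eta_1)\le(16C+48)\sigma^2D$. As $\eta_i(E_i)=1$, this proves \eqref{eqdist}.

Now scale so that $C_1\sigma^2=2$. Applying \eqref{eqdist} to level sets, we see that a $1$-Lipschitz function deviates from its median by more than $R$ with $\mu$-probability at most $4eMe^{-R^2/2}$. Let $f$ be $1$-Lipschitz, and let $c_f$ be a median of $f*\gamma$ under $\mu$. Gaussian concentration shows that $m=\mu*\gamma$ satisfies
\[
m(|f-c_f|>R)\le(4eM+2)\,e^{-R^2/8}.
\]
If $c$ is a small enough universal constant, then $2\kappa\le1/32$. Theorem \ref{thmmil} and Lemma \ref{lemsmooth} give $C_{LS}(\mu)\le4+32B(4eM+2)$. This proves Theorem \ref{thmmain}(1). \qed

\subsection{Variable curvature.}

Let $2c$ be a constant for which part (1) holds, and assume $\kappa\sigma^2\le c$. Conditions \eqref{eqvar} and \eqref{eqseg} imply
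\begin{equation}\label{eqmono}
\<\nabla V(y)-\nabla V(x),y-x\>\ge-\kappa|y-x|^2-\ell\,|y-x| .
\end{equation}
Put $\kappa'=2c/\sigma^2$ and $b=\ell^2\sigma^2/(2c)$. Integrating \eqref{eqmono} along a segment, we get
\[
V(y)-V(x)-\<\nabla V(x),y-x\>\ge-\frac\kappa2|y-x|^2-\ell|y-x|\ge-\frac{\kappa'}2|y-x|^2-b .
\]
Therefore the function
\[
V_0(y)=\sup_x\Big\{V(x)+\<\nabla V(x),y-x\>-\frac{\kappa'}2|y-x|^2\Big\}
\]
satisfies $V\le V_0\le V+b$, and $V_0+\kappa'|y|^2/2$ is convex. The probability measure proportional to $e^{-V_0}$ is thus $\kappa'$-semi-log-concave and $(\sigma,Me^b)$-subgaussian. Part (1) and the Holley--Stroock lemma give $C_{LS}(\mu)\le e^b\,C(Me^b)\,\sigma^2$. \qed

\begin{remark}
Only \eqref{eqmono} was used. Hence Theorem \ref{thmmain}(2) also holds when $V=V_1+V_2$ with $V_1,V_2$ of class $C^1$, $V_1+\kappa|x|^2/2$ convex and $|\nabla V_2|\le\ell/2$. \hfill$\diamondsuit$
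\end{remark}

\section{Examples and Applications.}\label{secappl}

\subsection{Transport inequalities and convergence to equilibrium.}

Let $P_t^*\nu$ be the law at time $t$ of the solution of $dX_t=\sqrt2\,dB_t-\nabla V(X_t)\,dt$ with initial law $\nu$.

\begin{corollary}
Under the assumptions of Theorem \ref{thmmain}(2), let $C=\max(2,C(M,\ell\sigma))$. For every $\nu$ with a finite second moment,
\begin{equation}\label{eqWI}
W_2^2(\nu,\mu)\le C\sigma^2H(\nu|\mu)\le\tfrac14C^2\sigma^4I(\nu|\mu).
\end{equation}
If in addition $\rho\ge\rho_0$ for some $\rho_0\le0$, then for all $t\ge0$,
\[
W_2(P_t^*\nu,\mu)\le\sqrt C\,e^{1+|\rho_0|\sigma^2}\,e^{-2t/(C\sigma^2)}\,W_2(\nu,\mu).
\]
\end{corollary}

\begin{proof}
Inequality \eqref{eqWI} follows from Theorem \ref{thmmain} and \cite{OV,BGL01}. For $t\le\sigma^2$, synchronous coupling gives $W_2(P_t^*\nu,\mu)\le e^{|\rho_0|t}W_2(\nu,\mu)$, which is enough. The log-Harnack inequality \cite{W10} gives
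\[
H(P_{\sigma^2}^*\nu|\mu)\le\Big(\frac1{4\sigma^2}+\frac{|\rho_0|}2\Big)W_2^2(\nu,\mu).
\]
After time $\sigma^2$ the entropy decays at rate $4/(C\sigma^2)$, and we conclude with \eqref{eqWI}.
\end{proof}

In particular \eqref{eqWI} supplies the transport-information inequality for the Euclidean cost that is assumed in \cite[Section 4]{CFG}. It does so without any condition on the sign of $\mu(\rho)$.

\subsection{Quasi-convex interactions.}

Here is a class of non-log-concave measures for which \eqref{eqsg} is automatic.

\begin{corollary}\label{corquasi}
Let $V(x)=\frac12|x|^2+\sum_{j=1}^pV_j(x)+\mathrm{const}$, where each $V_j\ge0$ is even, continuous and has convex sublevel sets. If $V+c|x|^2/2$ is convex, then $C_{LS}(\mu)$ is bounded by a universal constant.
\end{corollary}

\begin{proof}
Write $e^{-V_j}=\int_0^\infty\mathbf 1_{V_j\le s}\,e^{-s}ds$. This represents $\mu$ as a mixture of standard Gaussian measures conditioned on symmetric convex sets. Each of them is centered and $1$-uniformly log-concave, hence $1$-subgaussian. So $\mu$ is $1$-subgaussian, and Theorem \ref{thmmain}(1) applies.
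\end{proof}

\begin{remark}
Consider a finite connected graph, and the gradient model with density proportional to $\exp(-\sum_{i\sim j}v(\phi_i-\phi_j))$, pinned at one vertex. Assume that $v$ is even and $C^2$, that $v'(s)\ge s$ for $s\ge0$, and that $v''\ge-c$. Such a potential may be concave on arbitrarily long intervals. Apply Corollary \ref{corquasi} with the Euclidean norm $\sum_{i\sim j}(\phi_i-\phi_j)^2=\<\phi,\mathcal G^{-1}\phi\>$, where $\mathcal G$ is the Green function. We obtain
\[
\Ent_\mu(f^2)\le C\,\mu\big(\<\mathcal G\,\nabla f,\nabla f\>\big)
\]
with a universal $C$. Up to this constant, it is the logarithmic Sobolev inequality of the Gaussian free field, on every graph. See \cite{BCS} for Brascamp--Lieb inequalities for monotone potentials. \hfill$\diamondsuit$
\end{remark}

\section{Comparing with Wang's threshold.}\label{secwang}

In a fixed dimension, $\kappa\sigma^2<1$ is enough for a logarithmic Sobolev inequality. We show that this threshold cannot be reached with dimension-free constants, because two phases may coexist below it.

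\begin{proposition}
There are $2$-semi-log-concave and $\sigma$-subgaussian measures $\mu_n$ on $\R^n$, with $\sigma^2=0.43$, such that $\liminf_n C_P(\mu_n)/n>0$.
\end{proposition}

\begin{proof}
Let $p_s$ be the probability measure with density $e^{x^2}/Z(s)$ on $[-s,s]$. An integration by parts shows that its variance is $v(s)=\frac12(sZ'(s)/Z(s)-1)$. The function $v$ is strictly increasing, and $v(s)\ge s^2/3$ because the density increases with $|x|$. Hence
\[
p_s(x^{2j})\le s^{2j-2}v(s)\le(2j-1)!!\;v(s)^j\qquad(j\ge1),
\]
and $p_s$ is $\sqrt{v(s)}$-subgaussian. Summing six terms of the series, we find $\int_0^1e^{x^2}dx>1.4625$. So $Z'(1)/Z(1)<1.86$ and $v(1)<0.43$. Moreover $(\log Z)''=\frac{Z'}Z\big(2s-\frac{Z'}Z\big)$ is positive at $s=1$.

Fix $s_0<1<s_1$ such that $v\le0.43$ and $(\log Z)''>0$ on $[s_0,s_1]$. Choose $\alpha$ such that $\psi(s)=\log Z(s)-\alpha s$ takes the same value at $s_0$ and $s_1$. Let $\mu_n$ have a density proportional to
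\[
e^{|x|^2}\int_{s_0}^{s_1}\mathbf 1_{\{\max_i|x_i|\le s\}}\,e^{-n\alpha s}\,ds .
\]
By Pr\'ekopa's theorem the integral is log-concave in $x$, so $\mu_n$ is $2$-semi-log-concave. It is also the mixture of the measures $p_s^{\otimes n}$ with weight proportional to $e^{n\psi(s)}ds$, so it is $\sqrt{0.43}$-subgaussian.

The function $\psi$ is strictly convex, with $\psi'(s_0)<0<\psi'(s_1)$. So the mixing law converges to a law on $\{s_0,s_1\}$ that charges both points. Consequently, under $\mu_n$, the variable $|x|/\sqrt n$ converges in distribution to a variable taking each of the values $\sqrt{v(s_0)}\ne\sqrt{v(s_1)}$ with positive probability. The variance of the $1$-Lipschitz function $|x|$ is therefore of order $n$.
\end{proof}

The supremum of the admissible constants $c$ in Theorem \ref{thmmain} thus belongs to $(0,0.86]$. We do not know its value, and the constant given by our proof is very small.

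\begin{thebibliography}{99}

\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. Birkh\"auser, 2nd edition, 2008.

\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

\bibitem{BK} K.~Balasubramanian and S.~Kasiviswanathan. A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures. arXiv:2610.07728, 2026.

\bibitem{BB} R.~Bauerschmidt and T.~Bodineau. A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.} 276, 2019.

\bibitem{Bha} R.~Bhatia. \emph{Matrix analysis}. Springer, 1997.

\bibitem{Biz} P.~Bizeul. On the log-Sobolev constant of log-concave measures. arXiv:2306.12997, 2023.

\bibitem{BKL} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, 2026.

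\bibitem{Bob} S.~G. Bobkov. Isoperimetric and analytic inequalities for log-concave probability measures. \emph{Ann. Probab.} 27, 1999.

\bibitem{BGL01} S.~G. Bobkov, I.~Gentil and M.~Ledoux. Hypercontractivity of Hamilton--Jacobi equations. \emph{J. Math. Pures Appl.} 80, 2001.

\bibitem{BCS} S.~Buchholz, C.~Cotar and F.~Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field. arXiv:2608.14526, 2026.

\bibitem{CFG} P.~Cattiaux, M.~Fathi and A.~Guillin. Self-improvement of the Bakry-Emery criterion for Poincar\'e inequalities and Wasserstein contraction using variable curvature bounds. arXiv:2002.09221, 2020.

\bibitem{Csi} I.~Csisz\'ar. $I$-divergence geometry of probability distributions and minimization problems. \emph{Ann. Probab.} 3, 1975.

\bibitem{GRS} N.~Gozlan, C.~Roberto and P.-M. Samson. From concentration to logarithmic Sobolev and Poincar\'e inequalities. \emph{J. Funct. Anal.} 260, 2011.

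\bibitem{GSV} D.~Guo, S.~Shamai and S.~Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory} 51, 2005.

\bibitem{LZ} S.~Li and I.~Zadik. Functional inequalities from the fundamental limits of Bayesian estimation. arXiv:2611.05831, 2026.

\bibitem{Mil} E.~Milman. Isoperimetric and concentration inequalities: equivalence under curvature lower bound. \emph{Duke Math. J.} 154, 2010.

\bibitem{OAI} OpenAI. A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures. Preprint, \texttt{github.com/openai/math}, September 2026.

\bibitem{OV} F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 2000.

\bibitem{Rot} O.~S. Rothaus. Logarithmic Sobolev inequalities and the spectrum of Schr\"odinger operators. \emph{J. Funct. Anal.} 42, 1981.

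\bibitem{SZ} Song and Zhang. An $O(1)$ bound for the KLS constant. Preprint, 2026.

\bibitem{Vaz} J.~L. V\'azquez. A strong maximum principle for some quasilinear elliptic equations. \emph{Appl. Math. Optim.} 12, 1984.

\bibitem{Ver} R.~Vershynin. \emph{High-dimensional probability}. Cambridge University Press, 2018.

\bibitem{Vey} L.~Veysseire. Improved spectral gap bounds on positively curved manifolds. arXiv:1105.6080, 2011.

\bibitem{W97} F.-Y. Wang. Logarithmic Sobolev inequalities on noncompact Riemannian manifolds. \emph{Probab. Theory Related Fields} 109, 1997.

\bibitem{W01} F.-Y. Wang. Logarithmic Sobolev inequalities: conditions and counterexamples. \emph{J. Operator Theory} 46, 2001.

\bibitem{W10} F.-Y. Wang. Harnack inequalities on manifolds with boundary and applications. \emph{J. Math. Pures Appl.} 94, 2010.

\end{thebibliography}
\end{document}
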